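\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\Q}{\mathbf Q}
\newcommand{\CG}{\mathcal G}
\newcommand{\CS}{\mathcal S}
\newcommand{\CB}{\mathcal B}
\newcommand{\CW}{\mathcal W}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Limsup}{Limsup}
\DeclareMathOperator{\im}{Im}

\title{Fourier's Law for Hamiltonian Networks of Oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

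\begin{abstract}
Networks of anharmonic oscillators driven by heat baths are known to reach a steady state, but little is known about how the heat current depends on their size when there is no noise in the bulk. In this paper, we derive Fourier's law for deterministic networks made of cells of $n$ pinned oscillators with fixed random couplings, in the limit $n\to\infty$. The anharmonicity need not be small. We show that the conductivity is finite and positive at every temperature, and that in linear response the steady current through a slab of $L$ cells is exactly proportional to $1/(L+1)$. For anharmonic potentials which are homogeneous of degree two, we obtain the same law, together with local equilibrium, at finite temperature differences.
\end{abstract}

\section{Introduction}

The purpose of this paper is to derive Fourier's law of heat conduction for a class of networks of anharmonic oscillators whose dynamics is purely Hamiltonian. The network consists of cells of $n$ pinned oscillators each. Oscillators in adjacent cells are coupled by springs of random sign and of strength $n^{-1/2}$, which are chosen once and for all. A finite set of cells, the sample, touches large reservoirs made of the same material. We show that in the limit $n\to\infty$ the sample conducts heat like a network of resistors. In particular, the steady current through a slab is inversely proportional to its thickness.

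Existence and uniqueness of the steady state were proved for anharmonic chains in \cite{EPR,RT} and for networks in \cite{CEHR}. These results do not say how the current depends on the size of the system, which is the problem posed in \cite{BLR}. The harmonic chain violates Fourier's law, with or without random masses \cite{RLL,AH}. The law has been proved for models with noise in the bulk \cite{BLL,BO} and for independent particles \cite{LS}. For interacting Hamiltonian systems, there is a weak coupling limit leading to a stochastic model \cite{DL}, and a derivation under a closure approximation \cite{BK}. We refer to \cite{GLM,LLP} for recent reviews, and to \cite{Lu} for estimates on steady states of weakly anharmonic chains. We know of no earlier derivation of Fourier's law for an anharmonic network which uses neither noise nor a closure assumption.

Three observations make the proof work. First, as $n\to\infty$ each oscillator sees the others as a Gaussian bath, whose strength is given by its own susceptibility. Positivity of a spectral measure then forces this susceptibility to be bounded, \emph{whatever the anharmonicity}. This makes the conductivity finite, without any mixing estimate for the nonlinear dynamics. Second, divergence-free combinations of energy currents decouple from the rest of the system, which yields Ohm's law in any geometry. Third, for scale-invariant potentials the baths created by the neighbors of a cell add up to a thermal bath at their mean temperature, so that local equilibrium is exact.

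We impose the following conditions on the pinning potential:
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[C1:] It is symmetric.
\item[C2:] Its force is Lipschitz, and it is convex enough to keep the network stable.
\item[C3:] It is homogeneous of degree two.
\end{itemize}
C1 and C2 are assumed throughout. C3 is needed only far from equilibrium.

Several ingredients have a long history. The model is a classical, anharmonic version of Wegner's $n$-orbital model \cite{We}. The limit $n\to\infty$ is a dynamical mean-field theory \cite{SZ,GKKR,CLN}, which we derive by the cavity method \cite{MPV}; rigorous versions for Langevin spin glasses are in \cite{BG,DS}. For harmonic oscillators, our bound on the susceptibility is the familiar bound for free convolutions with a semicircle law \cite{Bi}. The decoupling of currents is a counterpart of the absence of vertex corrections in infinite dimension \cite{Kh}. Energy diffusion in a quantum chain of large cells was computed in \cite{GQS}.

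In \S\ref{s:setup} we define the model and state the results. In \S\ref{s:general} we determine the limit $n\to\infty$ for a somewhat more general system. We then show that the conductivity is finite (\S\ref{s:finite}), and prove Fourier's law in linear response (\S\ref{s:linear}) and far from equilibrium (\S\ref{s:far}).

Finally, we stress that $n\to\infty$ is taken before $t\to\infty$. Our results do not settle the problem of \cite{BLR} for fixed $n$, and they do not cover the Langevin baths or the potentials of higher degree of \cite{CEHR}.

\section{Setup and results}\label{s:setup}

Let $\Lambda$ be a finite set of cells, and let $(P_{xy})_{x,y\in\Lambda}$ be a symmetric matrix with non-negative entries and row sums $1$. The set of oscillators is $\CG=\Lambda\times\{1,\dots,n\}$, and we write $v\in x$ if $v$ belongs to the cell $x$. The state of $v$ is $z_v=(q_v,p_v)\in\R^d\times\R^d$, with $d\ge1$.

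Fix $g>0$. The couplings form a symmetric matrix $W$ with zero diagonal. Its entries above the diagonal are independent centered Gaussians with variances
\[
S_{vu}=g^2P_{xy}/n\;,\qquad v\in x,\ u\in y\;.
\]
The Hamiltonian is $H=\sum_xE_x$, where
\[
E_x=\sum_{v\in x}\Bigl(\frac{p_v^2}2+U(q_v)-\frac12\sum_{u\in\CG}W_{vu}\,q_v\cdot q_u\Bigr)\;,
\]
and the equations of motion are
\begin{equation}\label{e:ham}
\dot q_v=p_v\;,\qquad \dot p_v=-\nabla U(q_v)+\sum_uW_{vu}q_u\;.
\end{equation}
We have $\dot E_x=-\sum_yJ_{xy}$, where the current from $x$ to $y$ is
\[
J_{xy}=\frac12\sum_{v\in x,\,u\in y}W_{vu}\,(q_v\cdot p_u-p_v\cdot q_u)\;.
\]

\subsection{Potentials and initial states}

\noindent\textbf{Condition C1.} \emph{$U$ is invariant under permutations and sign changes of the $d$ coordinates.}

\smallskip
\noindent\textbf{Condition C2.} \emph{$U$ is differentiable, $\nabla U$ is $a$-Lipschitz for some $a<\infty$, and $U(q)-\frac72g|q|^2$ is convex.}

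\smallskip
\noindent\textbf{Condition C3.} \emph{$U(\lambda q)=\lambda^2U(q)$ for all $\lambda>0$.}

\begin{example}
Let $a_0\ge7g$ and let $b\ge0$ be arbitrary. The potential $\frac12a_0|q|^2+b\sqrt{1+|q|^2}$ satisfies C1 and C2. For $d=2$, the potential $\frac12a_0|q|^2+b\sqrt{(q^1)^4+(q^2)^4}$ satisfies C1--C3, and is equally anharmonic at all energies.
\end{example}

A temperature profile $(T_x)$ is \emph{admissible} if $T_x\le2T_y$ whenever $P_{xy}>0$. We set $\beta_x=1/T_x$ and $\beta_{xy}=(\beta_x+\beta_y)/2$, so that $\beta_{xy}^2\le\frac98\beta_x\beta_y$ when $P_{xy}>0$. The \emph{local Gibbs state} has density proportional to $\exp(-\sum_x\beta_xE_x)$. It is well defined on the event
\[
\CW=\bigl\{\|W\|\le3g,\ \|W^\beta\|\le3g\bigr\}\;,\qquad W^\beta_{vu}=\beta_{xy}(\beta_x\beta_y)^{-1/2}W_{vu}\;.
\]
We use the following consequence of \cite[Theorem 1.1]{BvH} and Gaussian concentration. Consider a symmetric matrix of size $O(n)$ with independent centered Gaussian entries, whose variances are $O(1/n)$ and sum to at most $\sigma^2$ in each row. For each $\delta>0$, its norm exceeds $2\sigma+\delta$ with probability at most $e^{-cn}$ when $n$ is large. Thus $\CW$ has probability at least $1-e^{-cn}$, and we always condition on it.

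We write $\langle\cdot\rangle$ and $\langle\cdot\,;\cdot\rangle$ for the mean and the covariance over the initial data at fixed $W$. We write $\E$ for the mean over both $W$ and the initial data.

\subsection{Reservoirs}

Let $\CS$ be a finite set of sample cells and $\CB$ a finite set of reservoirs. We are given weights $\bar P_{xy}\ge0$ for $x\in\CS$ and $y\in\CS\cup\CB$, which are symmetric on $\CS\times\CS$ and have row sums $1$. We assume that each $x\in\CS$ is joined to $\CB$ by a path of positive weights. A function $\psi$ on $\CS\cup\CB$ is \emph{harmonic} if $\psi_x=\sum_y\bar P_{xy}\psi_y$ for all $x\in\CS$.

Each reservoir consists of $M$ cells, with $M$ large. That is, $\Lambda=\CS\cup(\CB\times\{1,\dots,M\})$, we have $P=\bar P$ on $\CS\times\CS$, and
\[
P_{x,(b,m)}=\bar P_{xb}/M\;,\qquad P_{(b,m),(b,m)}=1-\sum_{x\in\CS}\bar P_{xb}/M\;.
\]
Distinct reservoir cells are not coupled. We put $J_{xb}=\sum_mJ_{x,(b,m)}$, and we extend functions on $\CS\cup\CB$ to $\Lambda$ by making them constant on each reservoir. We write $\Limsup$ for $\limsup_{M\to\infty}\limsup_{n\to\infty}$, and $\Lim X=\ell$ if $\Limsup|X-\ell|=0$.

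\subsection{Main results}

The first result defines the conductivity.

\begin{theorem}\label{t:kappa}
Assume C1 and C2, and let $T_x=T$ for all $x$. As $n\to\infty$, the law of $(z_v(t))_{t\ge0}$ converges to that of a stationary process $z^T=(q^T,p^T)$, which does not depend on $\Lambda$, $P$ or $v$. Let $C$ be the autocorrelation function of one component of $q^T$, and let
\begin{equation}\label{e:kappat}
\kappa_t=\frac{dg^2}{2T^2}\int_0^t\bigl(\dot C^2-C\ddot C\bigr)\,ds\;.
\end{equation}
Then $\kappa=\lim_{t\to\infty}\kappa_t$ exists, and
\[
\frac{dg^2}{12\,a^{3/2}}\;\le\;\kappa=\frac{dg^2}{T^2}\int_0^\infty\dot C^2\,ds\;\le\;\frac{d\sqrt g}2\;.
\]
\end{theorem}

We next start the sample and the reservoirs in the local Gibbs state with profile $T+\eps\psi$. The linear responses of the current and of the kinetic temperature are
\[
j_{xy}(t)=\frac1n\,\E\,\partial_\eps\langle J_{xy}(t)\rangle\big|_{\eps=0}\;,\qquad
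\theta_x(t)=\frac1{nd}\,\E\,\partial_\eps\Bigl\langle\sum_{v\in x}p_v^2(t)\Bigr\rangle\Big|_{\eps=0}\;,
\]
where the derivative is taken at fixed $W$, with $\|W\|\le3g$.

\begin{theorem}\label{t:linear}
Assume C1 and C2, and let $x\in\CS$ and $y\in\CS\cup\CB$.
\begin{enumerate}
\item If $\psi$ is harmonic, then for all $t\ge0$,
\[
\Lim\theta_x(t)=\psi_x\;,\qquad\Lim j_{xy}(t)=\kappa_t\,\bar P_{xy}(\psi_x-\psi_y)\;.
\]
\item Let $\psi$ be arbitrary, and let $\psi^*$ be the harmonic function which agrees with $\psi$ on $\CB$. Then
\[
\lim_{t\to\infty}\Limsup\Bigl|\frac1t\int_0^tj_{xy}(s)\,ds-\kappa\,\bar P_{xy}(\psi^*_x-\psi^*_y)\Bigr|=0\;.
\]
\end{enumerate}
\end{theorem}

Under C3, scaling shows that $z^T$ has the law of $\sqrt T\,z^1$, so that $\kappa_t$ does not depend on $T$. With $C$ computed at $T=1$, we then use the initial state
\begin{equation}\label{e:prepared}
\exp\Bigl(-\sum_x\beta_xE_x-\sum_x\frac{m_x}2\sum_{v\in x}|q_v|^2\Bigr)\;,\qquad
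m_x=\frac{g^2C(0)}4\sum_yP_{xy}T_y(\beta_x-\beta_y)^2\;.
\end{equation}
This is the local Gibbs state up to a term of second order in the temperature gradient.

\begin{theorem}\label{t:far}
Assume C1--C3. Let $(T_x)$ be an admissible harmonic profile, and start from \eqref{e:prepared}. Let $v\in x\in\CS$ and $y\in\CS\cup\CB$.
\begin{enumerate}
\item As $n\to\infty$ and then $M\to\infty$, the law of $(z_v(t))_{t\ge0}$ converges to that of the equilibrium process $z^{T_x}$.
\item For all $t\ge0$, we have $\Lim\E\bigl|n^{-1}J_{xy}(t)-\kappa_t\,\bar P_{xy}(T_x-T_y)\bigr|=0$.
\end{enumerate}
\end{theorem}

\begin{example}
For a slab, take $\CS=\{1,\dots,L\}$, $\CB=\{0,L+1\}$ and $\bar P_{x,x\pm1}=\frac12$. Harmonic profiles are linear, and the steady current per oscillator is
\[
\frac\kappa2\;\frac{T_0-T_{L+1}}{L+1}\;.
\]
Under C1 and C2, this holds to first order in $T_0-T_{L+1}$, whatever the initial profile $\psi$ in the slab. Under C3, it holds exactly for the initial state \eqref{e:prepared}. Any two temperatures $T_0,T_{L+1}>0$ are allowed, since the linear profile is admissible for large $L$.
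\end{example}

\begin{remark}
The harmonic potential is not excluded: the random couplings alone produce a resistance. The point is that the law holds for every anharmonicity allowed by C2. In Theorem~\ref{t:far}, we do not claim that other initial states are attracted to the steady state.
\end{remark}

\section{A general result about networks with large cells}\label{s:general}

With \S\ref{s:far} in mind, we replace \eqref{e:ham} by
\begin{equation}\label{e:gen}
\ddot q_v=-\nabla U_x(q_v)+\sum_uW_{vu}q_u+\int_0^t\sigma_x(t-s)q_v(s)\,ds+\tau_x(t)q_v(0)\;,\qquad v\in x\;,
\end{equation}
with $p_v=\dot q_v$, and we take an initial density proportional to
\begin{equation}\label{e:init}
\exp\Bigl(-\sum_x\sum_{v\in x}\Bigl(\frac{\beta_xp_v^2}2+\Phi_x(q_v)\Bigr)+\frac12\sum_{x,y}\beta_{xy}\sum_{v\in x,\,u\in y}W_{vu}\,q_v\cdot q_u\Bigr)\;.
\end{equation}
We assume throughout this section that:
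\begin{itemize}
\setlength{\itemsep}{0pt}
\item the profile is admissible, and the scalar functions $\sigma_x,\tau_x$ are continuous;
\item $U_x$ and $\Phi_x$ satisfy C1 and have Lipschitz gradients, and $\Phi_x-3g\beta_x|q|^2$ is convex;
\item $P$ is symmetric and non-negative, with row sums at most $4/3$.
\end{itemize}
Since $2(\frac98\cdot\frac43)^{1/2}<3$, the event $\CW$ still has probability at least $1-e^{-cn}$. In parts of the section we also need

\smallskip
\noindent\textbf{Condition H.} \emph{The $U_x$ are smooth, with bounded third and fourth derivatives.}

\smallskip
All times lie in an arbitrary fixed interval $[0,t_0]$. The letter $A$ denotes constants which do not depend on $n$.

\subsection{Concentration}

Let $e^{-\Psi}$ be a probability density on a convex set, with $\Psi(z)-c_0|z|^2/2$ convex. Then \cite{BL,Le}
\begin{equation}\label{e:poincare}
{\rm Var}\,X\le c_0^{-1}\,{\rm E}|\nabla X|^2\;,\qquad
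{\rm E}\,e^{s(X-{\rm E}X)}\le e^{s^2/(2c_0)}\quad\text{if }|\nabla X|\le1\;.
\end{equation}
This applies to \eqref{e:init}, with $c_0=3g$ for the scaled positions $\sqrt{\beta_x}\,q_v$. Since $\CW$ is convex, it also applies to the law of $W$, with $c_0$ of order $n$.

By Gronwall's inequality, the map $z(0)\mapsto z(t)$ is $A$-Lipschitz. This map is odd and \eqref{e:init} is even, so every linear form in $z(t)$ is centered and sub-Gaussian. Hence, for every $k\geq2$ and every matrix $B$, possibly depending on $W$,
\begin{equation}\label{e:moments}
\langle|Bz(t)|^k\rangle\le A_k\|B\|_\HS^k\;,
\end{equation}
where $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{l:compare}
Consider two systems as above with the same $\CG$ and the same temperatures, and with fixed couplings in $\CW$. Assume that the two right-hand sides of \eqref{e:gen}, evaluated on any path $q$, differ in Euclidean norm by at most $\eps(|\CG|^{1/2}+\sup|q|)$. Assume the same for the gradients of the two exponents in \eqref{e:init}. Then the initial data can be coupled so that the solutions $z,\tilde z$ satisfy
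\[
\Bigl\langle\sum_v\sup_{t\le t_0}|z_v(t)-\tilde z_v(t)|^2\Bigr\rangle\le A\eps^2|\CG|\;.
\]
\end{lemma}

\begin{proof}
Let $e^{-\Psi}$ and $e^{-\tilde\Psi}$ be the initial densities. Drive the two associated overdamped Langevin diffusions by the same Brownian motion. By convexity, their distance $r$ obeys $\dot r\le-c_0r+|\nabla(\Psi-\tilde\Psi)(\tilde z)|$. In the long-time limit, this gives a coupling with
$\langle|z(0)-\tilde z(0)|^2\rangle\le c_0^{-2}\langle|\nabla(\Psi-\tilde\Psi)(\tilde z(0))|^2\rangle\le A\eps^2|\CG|$.
Gronwall's inequality then gives the same bound for $z(t)-\tilde z(t)$ and for its time derivative. Integrating the latter proves the claim.
\end{proof}

\begin{remark}\label{r:uniform}
The constants in \eqref{e:moments} and Lemma~\ref{l:compare} depend only on $t_0$, $g$, $d$, the extreme temperatures, the Lipschitz constants of the $\nabla U_x$ and the bounds on $\sigma_x,\tau_x$. They do not depend on $\Lambda$ or on Condition H.
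\end{remark}

We define the overlaps $O_x$ and, under Condition H, the responses $\Gamma_x$ by
\[
O_x(t,s)=\frac1n\sum_{v\in x}z_v(t)\otimes z_v(s)\;,\qquad
\Gamma_x(t,s)=\frac1n\sum_{v\in x}\mathsf R_{vv}(t,s)\;.
\]
Here $\mathsf R_{vu}(t,s)$ is the derivative of $q_v(t)$ with respect to a jump of $p_u$ at time $s\le t$. The operator norm of $\mathsf R$ is at most $A$.

\begin{lemma}\label{l:conc}
The currents $n^{-1}J_{xy}(t)$ and the entries of $O_x(t,s)$ have variance at most $A/n$ under $\E$. Under Condition H, so do the entries of $\Gamma_x(t,s)$.
\end{lemma}

\begin{proof}
Let $X$ be one of these quantities. A variation $(\delta z,\delta W)$ of the initial data and of the couplings changes $z(t)$ by at most $A(|\delta z|+|z|\,\|\delta W\|_\HS)$. Under H, it changes the matrix of the linearized equation by a term of trace norm at most $A\sqrt n\,(|\delta z(t)|+\|\delta W\|_\HS)$. Using Duhamel's formula for $\Gamma_x$, we obtain in all cases
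\[
|\nabla_zX|\le An^{-1/2}\bigl(1+|z|/\sqrt n\bigr)\;,\qquad|\nabla_WX|\le A\bigl(1+|z|/\sqrt n\bigr)^2\;.
\]
Thus $\langle X;X\rangle\le A/n$ by \eqref{e:poincare} and \eqref{e:moments}.

The derivative of $\langle X\rangle$ in the direction $\delta W$ is $\langle\nabla_WX\cdot\delta W\rangle$ plus the covariance of $X$ with a quadratic form in $q$. This form has variance at most $A\|\delta W\|_\HS^2$. So $\langle X\rangle$ is an $A$-Lipschitz function on $\CW$, and its variance is at most $A/n$ by \eqref{e:poincare}.
\end{proof}

By C1, the mean of $\Gamma_x$ and the means of the four $d\times d$ blocks of $O_x$ are multiples of the identity.

\subsection{The effective oscillator}

Suppose we are given continuous scalar kernels $C_y(t,s)$ and $R_y(t,s)$, $y\in\Lambda$, where $C_y$ is positive semidefinite and $\beta_yC_y(0,0)\le1/(3g)$. For each cell $x$, we define a process in $\R^d$ by
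\begin{align}
\ddot q&=-\nabla U_x(q)+\sum_yh_y(t)+\int_0^t\sigma_x(t-s)q(s)\,ds+\tau_x(t)q(0)\;,\label{e:eff}\\
h_y(t)&=\xi_y(t)+g^2P_{xy}\Bigl(\int_0^tR_y(t,s)q(s)\,ds+\beta_{xy}C_y(t,0)\,q(0)\Bigr)\;.\label{e:force}
\end{align}
The $\xi_y$ are independent centered Gaussian processes with covariances $g^2P_{xy}C_y(t,s)\,{\rm Id}$. The initial condition is independent of them, with density proportional to
\begin{equation}\label{e:effinit}
\exp\Bigl(-\frac{\beta_xp^2}2-\Phi_x(q)+\frac{\alpha_x|q|^2}2\Bigr)\;,\qquad
\alpha_x=g^2\sum_yP_{xy}\beta_{xy}^2C_y(0,0)\le\frac{g\beta_x}2\;.
\end{equation}
We call the kernels \emph{self-consistent} if, for every $x$, this process satisfies
\[
C_x(t,s)={\rm E}\,q^1(t)q^1(s)\;,\qquad R_x(t,s)={\rm E}\,\frac{\partial q^1(t)}{\partial p^1(s)}\;.
\]

\begin{proposition}\label{p:unique}
Under Condition H, there is at most one self-consistent family.
\end{proposition}

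\begin{proof}
For $\alpha_x\le g\beta_x/2$, the positions in \eqref{e:effinit} satisfy \eqref{e:poincare} with $c_0=5g\beta_x$. Hence
\[
\partial_{\alpha_x}{\rm E}\,q^1(0)^2=\frac1{2d}{\rm Var}\,|q(0)|^2\le\frac2{(5g\beta_x)^2}\;.
\]
The numbers $\beta_xC_x(0,0)$ therefore solve a fixed point equation whose Lipschitz constant, in the maximum norm, is at most $\frac32\cdot\frac2{25}<1$. So two self-consistent families have the same initial laws.

Let $\Delta(t)$ be the largest difference between their kernels on $[0,t]^2$. Interpolate linearly between the two families, and differentiate the means of $q^1(t)q^1(s)$ and $\partial q^1(t)/\partial p^1(s)$ along the interpolation. By Gronwall's inequality, the deterministic kernels in \eqref{e:force} contribute at most $A\int_0^t\Delta$.

For the noise, Gaussian integration by parts gives the difference of the two covariances, integrated over $[0,t]^2$ against the mean second derivative of the observable with respect to the forcing. By H, the first three derivatives of $q(t)$ with respect to the forcing have bounded kernels. So this contribution is at most $A\int_0^t\int_0^t\Delta(s\vee s')\,ds\,ds'$. Altogether $\Delta(t)\le A\int_0^t\Delta$, and $\Delta$ vanishes.
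\end{proof}

\subsection{Convergence}

For $v\in x$, let $h_{v,y}(t)=\sum_{u\in y}W_{vu}q_u(t)$ be the force exerted on $v$ by the cell $y$.

\begin{theorem}\label{t:limit}
Assume Condition H. Then a self-consistent family exists, and
\[
\E\,q_v^1(t)q_v^1(s)\to C_x(t,s)\;,\qquad \E\,\Gamma_x(t,s)\to R_x(t,s)\,{\rm Id}\qquad\text{as }n\to\infty\;.
\]
Moreover, the path $z_v(\cdot)$ and any finite number of values $h_{v,y}(t)$ converge jointly in law to those of \eqref{e:eff}--\eqref{e:effinit}. Their second moments at fixed times also converge.
\end{theorem}

\begin{proof}
The means in the statement are bounded and equicontinuous in $(t,s)$. We pass to a subsequence along which they converge, and call the limits $C_x$ and $R_x$. By \eqref{e:poincare}, $\beta_xC_x(0,0)\le1/(3g)$. By Proposition~\ref{p:unique}, it suffices to prove that these kernels are self-consistent and that the last two claims hold along the subsequence.

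Fix $v\in x$ and let $w=(W_{vu})_{u\ne v}$. The \emph{cavity system} is obtained by removing $v$, and we mark its quantities by a prime. Lemma~\ref{l:conc} applies to it.

\smallskip
\emph{Step 1: Change of measure.} Let $\Q$ be the law under which the following three objects are independent:
\begin{itemize}
\setlength{\itemsep}{0pt}
\item the cavity system, with its couplings conditioned on their own event $\CW'$, and with its own initial law \eqref{e:init};
\item the Gaussian vector $w$;
\item $z_v(0)$, with density proportional to $e^{-\beta_xp^2/2-\Phi_x(q)}$.
\end{itemize}
Put $\xi_y(t)=\sum_{u\in y}w_uq'_u(t)$ and $\zeta=\sum_y\beta_{xy}\xi_y(0)$. The true law has the density
\[
(1+o(1))\,\mathbf 1_\CW\,\rho/Z\;,\qquad \rho=e^{q_v(0)\cdot\zeta}\;,\qquad Z=\Q(\rho\mid W)\;,
\]
with respect to $\Q$. We have $Z\ge1$ by Jensen's inequality. On $\CW$, the row of $W^\beta$ indexed by $v$ has norm at most $3g$. So \eqref{e:poincare} gives $\Q(e^{s\cdot\zeta}\mid W)\le\exp(\frac32g\beta_x|s|^2)$ for $s\in\R^d$. Since $\frac32(\frac54)^2<3$, it follows that
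\begin{equation}\label{e:ui}
\Q(\rho^{5/4}\mid W)\le A\qquad\text{on }\CW\;.
\end{equation}
In particular, convergence in probability under $\Q$ implies the same under the true law.

\smallskip
\emph{Step 2: The reaction of the network.} We work under $\Q$, on the event $\CW$, whose probability tends to $1$. The mean of $|\xi_y(0)|^2+\int_0^{t_0}|\dot\xi_y|^2$ is bounded, so the $\xi_y$ are tight in the uniform topology. Let $\delta=(q_u-q'_u)_{u\ne v}$ and $q_*=\sup_{t\le t_0}|q_v(t)|$. By Gronwall's inequality,
\[
|\delta(t)|+|\dot\delta(t)|\le A\int_0^t|q_v|\,ds\;,\qquad q_*\le A\Bigl(|z_v(0)|+\sum_y\sup|\xi_y|\Bigr)\;.
\]
Thus $q_*$ and $\sup(|\delta|+|\dot\delta|)$ are bounded in probability, and $O_y-O'_y\to0$. The matrices of the two linearized equations differ by a term of trace norm at most $A\sqrt n\,(1+|\delta|)$, so that also $\Gamma_y-\Gamma'_y\to0$. By Step~1 and Lemma~\ref{l:conc}, the position block of $O'_y$ and the matrix $\Gamma'_y$ converge to $C_y\,{\rm Id}$ and $R_y\,{\rm Id}$.

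Linearizing the equation for $\delta$ around the cavity trajectory gives
\[
\delta^1_u(t)=\int_0^t\sum_{u'}\mathsf R'_{uu'}(t,s)\,w_{u'}\,q_v(s)\,ds\;.
\]
By H, Taylor's formula and Gronwall's inequality,
\[
|\delta(t)-\delta^1(t)|\le A\int_0^t\Bigl(\sum_u|\delta^1_u(s)|^4\Bigr)^{1/2}ds\;.
\]
Given the cavity system, each entry of $\sum_{u'}\mathsf R'_{uu'}w_{u'}$ is a centered Gaussian of variance at most $A/n$. So the right-hand side is $O(q_*^2n^{-1/2})$ in probability. Similarly, $\sum_{u\in y}\sum_{u'}w_u\mathsf R'_{uu'}w_{u'}$ has conditional mean $g^2P_{xy}\Gamma'_y$ and conditional variance at most $A/n$. Since $h_{v,y}=\xi_y+\sum_{u\in y}w_u\delta_u$, we conclude that
\begin{equation}\label{e:reaction}
h_{v,y}(t)=\xi_y(t)+g^2P_{xy}\int_0^tR_y(t,s)q_v(s)\,ds+e_y(t)\;.
\end{equation}
Here $e_y(t)\to0$ for each $t$, and $\int_0^{t_0}|e_y|\to0$, both in probability.

\smallskip
\emph{Step 3: The law of the noise.} Given the cavity system, the $\xi_y$ are independent Gaussian processes whose covariances are $g^2P_{xy}$ times the cavity overlaps. Under $\Q$, they therefore converge to independent Gaussian processes with covariances $g^2P_{xy}C_y\,{\rm Id}$, which are independent of $z_v(0)$.

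We claim that $Z$ converges in probability to the mean of $\rho$ under this limiting law. Take two copies $q^{(1)},q^{(2)}$ of the initial cavity positions which are independent given the couplings. They are centered with bounded covariance operator, so $n^{-1}\sum_{u\in y}q^{(1)}_u\otimes q^{(2)}_u\to0$ in $L^2$. The two resulting copies of $\zeta$, built with the same $w$, are thus asymptotically independent. Hence for each $K$, the variable $\Q(\min(\rho,K)\mid W)$ has a convergent mean and a vanishing variance. The bound \eqref{e:ui} lets us send $K\to\infty$, which proves the claim.

Using \eqref{e:ui} again, the true law of $(z_v(0),\xi)$ converges to the limiting law above, weighted by $e^{q(0)\cdot\zeta}$ and normalized. Given $q(0)$, this weight shifts the Gaussian process $\xi_y(t)$ by $g^2P_{xy}\beta_{xy}C_y(t,0)q(0)$, and its mean is $e^{\alpha_x|q(0)|^2/2}$. This turns \eqref{e:reaction} into \eqref{e:force} and yields \eqref{e:effinit}. The solution of the equation for $q_v$ depends continuously on $z_v(0)$, $\xi$ and $e$, which gives the convergence in law. Second moments converge by \eqref{e:moments}.

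\smallskip
\emph{Step 4: Self-consistency.} The equation for $C_x$ follows from Step~3. To obtain that for $R_x$, add a jump of size $\eps$ to $p^1_v$ at time $s$. This does not affect the cavity system, and \eqref{e:reaction} and Step~3 remain valid. So $\E\,q^1_v(t)$ converges, for each $\eps$, to the corresponding mean for the effective oscillator. By H, the second derivatives in $\eps$ are bounded uniformly in $n$. Hence the first derivatives at $\eps=0$ converge too. Since the oscillators of a cell are exchangeable, this is the equation for $R_x$.
\end{proof}

\section{Finite conductivity}\label{s:finite}

In this section, we prove Theorem~\ref{t:kappa}. We take $\beta_x=\beta=1/T$, $U_x=U$, $\Phi_x=\beta U$ and $\sigma_x=\tau_x=0$, and we assume Condition H until the last step.

The self-consistent kernels of a single cell with $P=1$ are also self-consistent for every $P$ with row sums $1$. By Proposition~\ref{p:unique}, the limit in Theorem~\ref{t:limit} therefore does not depend on $\Lambda$, $P$ or $v$. The Gibbs state is invariant, so the limit is stationary and $C_x(t,s)=C(t-s)$. Integration by parts in the initial momenta gives
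$\langle\partial q^1_v(t)/\partial p^1_v(0)\rangle=\beta\langle q^1_v(t)p^1_v(0)\rangle$.
Hence $R_x(t,s)=R(t-s)$, with
\[
R=-\beta\dot C\;.
\]
The total force $h=\sum_yh_y$ on the effective oscillator is
\begin{equation}\label{e:eqforce}
h(t)=\xi(t)+g^2\int_0^tR(t-s)q(s)\,ds+g^2\beta C(t)q(0)\;,
\end{equation}
where $\xi$ has covariance $g^2C(t-s)\,{\rm Id}$ and is independent of $q(0)$.

By C2 and \eqref{e:poincare}, $\beta C(0)\le1/(4g)$. Moreover, $\dot R(t)=\beta\,{\rm E}\,p^1(t)p^1(0)$, and at finite $n$ we have $\langle(\dot p_v^1)^2\rangle=T\langle\partial_1^2U(q_v)\rangle\le Ta$. Thus
\begin{equation}\label{e:Rlip}
R(0)=0\;,\qquad\dot R(0)=1\;,\qquad|\dot R|\le1\;,\qquad\dot R\text{ is $\sqrt a$-Lipschitz}\;.
\end{equation}

The following bound on the susceptibility $\chi(\lambda)=\int_0^\infty e^{-\lambda t}R(t)\,dt$ is the key estimate.

\begin{proposition}\label{p:chi}
For ${\rm Re}\,\lambda>0$, we have $|\chi(\lambda)|\le1/g$.
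\end{proposition}

\begin{proof}
Let $D(t)={\rm E}\,h^1(t)q^1(0)$ and $F(t)={\rm E}\,h^1(t)h^1(0)$. At finite $n$, the position of $v$ and the force on $v$ are functions of the positions, so they form a stationary, time-reversible process. Passing to the limit and using Bochner's theorem, we get
\[
\begin{pmatrix}C&D\\D&F\end{pmatrix}(t)=\int_0^\infty\cos(\omega t)\,\nu(d\omega)\;,
\]
where $\nu$ is a finite measure with values in the real positive semidefinite matrices.

We now use \eqref{e:eqforce} and its special case $h(0)=\xi(0)+g^2\beta C(0)q(0)$. With $*$ denoting convolution on $[0,t]$, they give
\[
D=g^2R*C+g^2\beta C(0)\,C\;,\qquad F=g^2C+g^2R*D+g^2\beta D(0)\,C\;.
\]
For $X\in\{C,D,F\}$, let $\hat X$ be the Laplace transform of $X$, let $\nu_X$ be the corresponding entry of $\nu$, and set
\[
\chi_X(\lambda)=\beta\bigl(X(0)-\lambda\hat X(\lambda)\bigr)=\beta\int\frac{\omega^2}{\omega^2+\lambda^2}\,\nu_X(d\omega)\;.
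\]
Then $\chi_C=\chi$. Substituting $\lambda\hat X=X(0)-T\chi_X$ into the Laplace transforms of the two equations, we find
\[
\chi_D=g^2\chi^2\;,\qquad\chi_F=g^2\chi+g^4\chi^3\;.
\]

If $\im\lambda<0$, then $\omega^2/(\omega^2+\lambda^2)$ has positive imaginary part for $\omega>0$. Hence
$(\im\chi_D)^2\le\im\chi_C\,\im\chi_F$.
Write $\chi=r+is$. We have $s>0$, because $C$ is not constant. The inequality reads
\[
4g^4r^2s^2\le s^2\bigl(g^2+g^4(3r^2-s^2)\bigr)\;,
\]
that is, $g^2(r^2+s^2)\le1$. The other values of $\lambda$ follow by conjugation and continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:kappa}]
We have $R(t)=\beta\int\omega\sin(\omega t)\,\nu_C(d\omega)$ and $\beta\int\omega^2\,d\nu_C=1$. For $\eta>0$, let
\[
f(k)=\im\chi(\eta-ik)=\int_0^\infty e^{-\eta t}R(t)\sin(kt)\,dt\;.
\]
The function $k\mapsto\int_0^\infty e^{-\eta t}\sin(\omega t)\sin(kt)\,dt$ is a difference of two Poisson kernels, each of mass $\pi/2$. Hence
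\[
\int_\R|f|\,dk\le\pi\beta\int\omega\,d\nu_C\le\pi\sqrt{\beta C(0)}\;.
\]
By Plancherel's identity and Proposition~\ref{p:chi},
\[
\int_0^\infty e^{-2\eta t}R^2\,dt=\frac1\pi\int_\R f^2\,dk\le\frac{\sqrt{\beta C(0)}}g\le\frac1{2g^{3/2}}\;.
\]
Letting $\eta\to0$, we obtain
\begin{equation}\label{e:L2}
g^2\int_0^\infty R^2\,dt\le\tfrac12\sqrt g\;.
\end{equation}

We now remove Condition H. Let $U^\eps$ be the convolution of $U$ with a smooth radial probability density supported in the ball of radius $\eps$. It satisfies C1, C2 and H, and $|\nabla U^\eps-\nabla U|\le a\eps$. By Lemma~\ref{l:compare} and exchangeability, the laws of $z_v(\cdot)$ for $U$ and for $U^\eps$ are within $A\eps$ of each other, uniformly in $n$. The distance here is the quadratic Wasserstein distance for the uniform norm on $[0,t_0]$.

So the laws for $U$ converge as well, and the limit is again independent of $\Lambda$, $P$ and $v$. The functions $C$, $\dot C$ and $\ddot C$ are second moments of the limiting process. Therefore, locally uniformly in $t$,
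\begin{equation}\label{e:moll}
|C^\eps-C|+|\dot C^\eps-\dot C|+|\ddot C^\eps-\ddot C|\le A\eps\;.
\end{equation}
In particular, \eqref{e:Rlip} and \eqref{e:L2} hold for $U$.

Finally, an integration by parts in \eqref{e:kappat} gives
\[
\kappa_t=dg^2\int_0^tR^2\,ds+\frac{dg^2\beta}2\,C(t)R(t)\;.
\]
The function $C$ is bounded, and $R$ tends to $0$ because it is Lipschitz and square integrable. So $\kappa_t\to dg^2\int_0^\infty R^2$, and the upper bound is \eqref{e:L2}. By \eqref{e:Rlip}, $R(t)\ge t/2$ for $t\le a^{-1/2}$, which gives the lower bound.
\end{proof}

\section{Linear response}\label{s:linear}

In this section, we prove Theorem~\ref{t:linear}. All averages are taken in equilibrium at temperature $T$. For antisymmetric functions $f,f'$ on $\Lambda\times\Lambda$, we set
\[
J_f=\frac12\sum_{x,y}f_{xy}J_{xy}\;,\qquad(\dv f)_x=\sum_yP_{xy}f_{xy}\;,\qquad(f,f')=\frac12\sum_{x,y}P_{xy}f_{xy}f'_{xy}\;,
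\]
and $\|f\|^2=(f,f)$. We write $|\dv f|$ for the Euclidean norm of $\dv f$, and we put $K_x=\sum_{v\in x}p_v^2$.

\begin{proposition}\label{p:decouple}
For each $t_0$, there is a constant $A$, independent of $\Lambda$ and $P$, such that for $t\le t_0$,
\begin{align*}
\limsup_{n\to\infty}\Bigl|\frac1n\E\,J_f(0)J_{f'}(t)-T^2\dot\kappa_t\,(f,f')\Bigr|&\le A\,|\dv f|\,\|f'\|\;,\\
\limsup_{n\to\infty}\Bigl|\frac1n\E\,J_f(0)K_x(t)\Bigr|&\le A\,|\dv f|\;.
\end{align*}
\end{proposition}

\begin{proof}
Let $X=J_{f'}$ with $\|f'\|=1$, or let $X=K_x$. For $v\in x$ and $u\in y$, write $f_{vu}=f_{xy}$. Since $\E\sum_{v,u}(f'_{vu}W_{vu})^2\le An$, the bounds \eqref{e:poincare} and \eqref{e:moments} give
\begin{equation}\label{e:gradX}
\E\langle X;X\rangle+\E|\nabla_zX|^2\le An\;.
\end{equation}

By Lemma~\ref{l:conc} and Theorem~\ref{t:kappa}, all the overlaps $O_y(s,0)$ converge to the same deterministic matrix. Its blocks $qq$, $qp$, $pq$ and $pp$ are $C(s)$, $-\dot C(s)$, $\dot C(s)$ and $-\ddot C(s)$ times the identity. By \eqref{e:moments}, the convergence holds in every $L^k$. Consequently, the matrices $\mathcal D_x(s)=\sum_yP_{xy}f_{xy}O_y(s,0)$ satisfy
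\begin{equation}\label{e:divsmall}
\limsup_{n\to\infty}\frac1n\,\E\sum_x\sum_{v\in x}|\mathcal D_x(s)|^2|z_v(0)|^2\le A\,|\dv f|^2\;.
\end{equation}

We have $J_f=\sum_{v<u}W_{vu}N_{vu}$, where $N_{vu}=\frac12f_{vu}(q_v\cdot p_u-p_v\cdot q_u)$. Gaussian integration by parts gives
\[
\E\,J_f(0)X(t)=\sum_{v<u}S_{vu}\,\E\,\partial_{W_{vu}}\langle N_{vu}(0)X(t)\rangle+o(1)\;.
\]
To handle the conditioning on $\CW$, insert a Lipschitz cutoff which equals $1$ for $\|W\|\le\frac52g$ and $0$ for $\|W\|\ge3g$. The resulting errors are bounded by a power of $n$ times $e^{-cn}$. The flow is locally Lipschitz in $W$, so the derivatives exist almost everywhere. There are three contributions.

\smallskip
\emph{The explicit dependence of $X$ on $W$.} This is absent for $X=K_x$. For $X=J_{f'}$, it gives
\[
\frac18\sum_{v,u}S_{vu}f_{vu}f'_{vu}\,\E\bigl[(q_v\cdot p_u-p_v\cdot q_u)(0)\,(q_v\cdot p_u-p_v\cdot q_u)(t)\bigr]\;.
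\]
Summing over $v\in x$ and $u\in y$ turns each of the four products into $n^2$ times the trace of a product of two blocks of overlaps. After division by $n$, the expression converges to
\[
\tfrac12dg^2\bigl(\dot C^2-C\ddot C\bigr)(t)\,(f,f')=T^2\dot\kappa_t\,(f,f')\;.
\]

\smallskip
\emph{The dependence of the flow on $W$.} This gives the mean of $\nabla_zX\cdot\delta z(t)$, where $\delta z$ is the variation of the trajectory in the direction $\delta W_{vu}=S_{vu}N_{vu}(0)$. The additional force on $v\in x$ at time $s$ is
\[
\frac12\sum_uS_{vu}f_{vu}\bigl(q_v(0)\cdot p_u(0)-p_v(0)\cdot q_u(0)\bigr)\,q_u(s)\;,
\]
whose norm is at most $A|\mathcal D_x(s)|\,|z_v(0)|$. By Gronwall's inequality, \eqref{e:gradX} and \eqref{e:divsmall}, this contribution is at most $n(A|\dv f|+o(1))$.

\smallskip
\emph{The dependence of the Gibbs state on $W$.} This gives $\beta\,\E\langle X(t)Y\rangle$, where, at time $0$,
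\[
Y=-\frac12\sum_vp_v\cdot(b_v-b'_v)\;,\qquad
b_v=\sum_uS_{vu}f_{vu}(q_v\cdot q_u)\,q_u\;,\qquad
b'_v=\sum_uS_{vu}f_{vu}\langle q_v\cdot q_u\rangle\,q_u\;.
\]
Since $Y$ is linear in $p$, we have $\langle Y\rangle=0$ and $\langle Y^2\rangle=\frac T4\langle|b-b'|^2\rangle$. Now $|b_v|\le A|\mathcal D_x(0)|\,|z_v|$. Also $b'=Bq$ with $\|B\|_\HS^2=O(1/n)$, because the covariance operator of $q$ is bounded. By the Cauchy--Schwarz inequality, \eqref{e:gradX} and \eqref{e:divsmall}, this contribution is also at most $n(A|\dv f|+o(1))$.
\end{proof}

\begin{remark}
Let $\Lambda$ be a discrete torus with translation-invariant nearest-neighbor weights, and let $J_f$ be the total current in one direction. Then $\dv f=0$, and the proposition identifies $\kappa\|f\|^2/|\Lambda|$ with the Green--Kubo conductivity per oscillator.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:linear}]
Let $E_\psi=\sum_x\psi_xE_x$ and $(\nabla\psi)_{xy}=\psi_x-\psi_y$, so that $\dot E_\psi=-J_{\nabla\psi}$. The linear response of an observable $X$ is
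\begin{equation}\label{e:kubo}
\beta^2\langle X(t);E_\psi\rangle=\beta^2\langle X;E_\psi\rangle+\beta^2\int_0^t\langle J_{\nabla\psi}(0)X(s)\rangle\,ds\;.
\end{equation}
The first term on the right vanishes if $X$ is a current, and equals $nd\,\psi_x$ if $X=K_x$. By \eqref{e:gradX}, the integrands are $O(n)$ uniformly in $s$, so Proposition~\ref{p:decouple} may be integrated in time.

Suppose that $f$ does not depend on the label $m$ of the reservoir cells, nor on $M$, and that $\dv f=0$ on $\CS$. On each of the $M|\CB|$ reservoir cells, $\dv f$ is $O(1/M)$. Hence
\begin{equation}\label{e:divM}
|\dv f|=O(M^{-1/2})\;.
\end{equation}
Write $J_{xy}=J_{f'}$, where $f'$ is $\pm1$ on the links between $x$ and $y$ and $0$ elsewhere. Then $\|f'\|^2=\bar P_{xy}$ and $(\nabla\psi,f')=\bar P_{xy}(\psi_x-\psi_y)$. If $\psi$ is harmonic, \eqref{e:divM} applies to $f=\nabla\psi$. Part~1 now follows from \eqref{e:kubo} and Proposition~\ref{p:decouple}.

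For part~2, write $\psi=\psi^*+\phi$, where $\phi$ is supported in $\CS$. By part~1 and Theorem~\ref{t:kappa}, $\psi^*$ produces the claimed limit. The contribution of $\phi$ to the time average is at most
\begin{equation}\label{e:CS}
\frac{\beta^2}t\Bigl(\frac1n\E\langle E_\phi;E_\phi\rangle\Bigr)^{1/2}\Bigl(\frac1n\E\Bigl(\int_0^tJ_{f'}\,ds\Bigr)^2\Bigr)^{1/2}\;.
\end{equation}
By \eqref{e:poincare} and \eqref{e:moments}, $\E\langle E_\phi;E_\phi\rangle\le An$, uniformly in $M$.

Solving a Dirichlet problem on $\CS$, we write $f'=f''+\nabla\phi'$, where $\phi'$ is supported in $\CS$ and $\dv f''=0$ on $\CS$. The integral of $J_{\nabla\phi'}$ equals $E_{\phi'}(0)-E_{\phi'}(t)$. Its second moment is at most $An$, uniformly in $t$ and $M$. For $f''$, Proposition~\ref{p:decouple} and \eqref{e:divM} give
\[
\Lim\frac1n\E\Bigl(\int_0^tJ_{f''}\,ds\Bigr)^2=2T^2\|f''\|^2\int_0^t\kappa_s\,ds\;,
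\]
which is $O(t)$ by Theorem~\ref{t:kappa}. The $\Limsup$ of \eqref{e:CS} is therefore $O(t^{-1/2})$.
\end{proof}

\section{Far from equilibrium}\label{s:far}

In this section, we prove Theorem~\ref{t:far}. Two things prevent local equilibrium from being exactly self-consistent in the sense of \S\ref{s:general}: the potential need not satisfy Condition H at the origin, and the profile is not harmonic in the reservoir cells. We first solve a modified system in which both defects are repaired, and then compare it with the original one.

\subsection{An exact solution}

Let $\eps=1/M$, and let $U^\eps$ be as in \S\ref{s:finite}. Let $C^\eps$, $R^\eps=-\dot C^\eps$ and $\kappa^\eps_t$ be its equilibrium quantities at $T=1$. Define
\[
\eta_x=\sum_yP_{xy}\frac{T_y}{T_x}-1\;.
\]
This vanishes on $\CS$, and is $O(1/M)$ on the reservoir cells. The \emph{modified system} is \eqref{e:gen}--\eqref{e:init} with weights $\tilde P_{xy}=P_{xy}-\eta_x\delta_{xy}$ and with
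\begin{gather*}
U_x(q)=T_xU^\eps\bigl(q/\sqrt{T_x}\bigr)\;,\qquad\sigma_x=\eta_xg^2R^\eps\;,\qquad\tau_x=\tfrac12\eta_xg^2C^\eps\;,\\
\Phi_x(q)=\beta_xU_x(q)+\tfrac12\bigl(m^\eps_x-\eta_x\beta_xg^2C^\eps(0)\bigr)|q|^2\;.
\end{gather*}
Here $m_x^\eps$ is defined as in \eqref{e:prepared}, with $C^\eps$ in place of $C$. For large $M$, this system satisfies all the assumptions of \S\ref{s:general}, including Condition H.

\begin{proposition}\label{p:exact}
Consider the modified system and let $n\to\infty$. For $v\in x$, the process $z_v/\sqrt{T_x}$ converges in law to the equilibrium process of $U^\eps$ at $T=1$. Moreover, $n^{-1}J_{xy}(t)$ converges in $L^1$ to $\kappa_t^\eps P_{xy}(T_x-T_y)$ for all $x,y\in\Lambda$.
\end{proposition}

\begin{proof}
We check that the kernels $C_x(t,s)=T_xC^\eps(t-s)$ and $R_x(t,s)=R^\eps(t-s)$ are self-consistent. By the definition of $\tilde P$,
\[
\sum_y\tilde P_{xy}T_y=T_x\;,\qquad\sum_y\tilde P_{xy}=1-\eta_x\;.
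\]
We also have $\beta_{xy}T_y=\frac12(\beta_xT_y+1)$ and $\beta_{xy}^2T_y=\beta_x+\frac14T_y(\beta_x-\beta_y)^2$. Inserting the kernels into \eqref{e:eff}--\eqref{e:effinit}, we find:
\begin{itemize}
\setlength{\itemsep}{0pt}
\item the total noise has covariance $T_xg^2C^\eps(t-s)\,{\rm Id}$;
\item the total memory kernel is $(1-\eta_x)g^2R^\eps+\sigma_x=g^2R^\eps$;
\item the total coefficient of $q(0)$ is $(1-\frac12\eta_x)g^2C^\eps+\tau_x=g^2C^\eps$;
\item $\alpha_x=(1-\eta_x)\beta_xg^2C^\eps(0)+m_x^\eps$, and therefore
$\Phi_x-\frac12\alpha_x|q|^2=\beta_x\bigl(U_x-\frac12g^2C^\eps(0)|q|^2\bigr)$.
\end{itemize}
So $q/\sqrt{T_x}$ has the initial law and the equation of the equilibrium effective oscillator of $U^\eps$ at $T=1$. The kernels are thus self-consistent, and the first claim follows from Theorem~\ref{t:limit} and Proposition~\ref{p:unique}.

Let now $x\ne y$, and let $I_{xy}={\rm E}\,p(t)\cdot h_y(t)$ for the effective oscillator of the cell $x$. By Theorem~\ref{t:limit} and Lemma~\ref{l:conc}, $n^{-1}J_{xy}(t)$ converges in $L^1$ to $\frac12(I_{yx}-I_{xy})$. We evaluate $I_{xy}$ from \eqref{e:force}, using Gaussian integration by parts for the term containing $\xi_y$:
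\[
I_{xy}=dg^2P_{xy}\Bigl(-T_y\int_0^tC^\eps\ddot C^\eps\,ds-T_x\int_0^t(\dot C^\eps)^2\,ds+\beta_{xy}T_xT_y\,C^\eps(t)\dot C^\eps(t)\Bigr)\;.
\]
The last term is symmetric in $x$ and $y$. Comparing with \eqref{e:kappat}, we obtain $\frac12(I_{yx}-I_{xy})=\kappa^\eps_tP_{xy}(T_x-T_y)$.
\end{proof}

\subsection{Return to the Hamiltonian system}

\begin{proof}[Proof of Theorem~\ref{t:far}]
We obtain the couplings $\tilde W$ of the modified system from $W$ by multiplying the diagonal block of each reservoir cell by $(\tilde P_{xx}/P_{xx})^{1/2}=1+O(1/M)$. The two conditionings exclude events of exponentially small probability, which we may ignore by \eqref{e:moments}. Then $\|W-\tilde W\|\le A/M$.

By C3, we have $\nabla U(q)=\sqrt{T_x}\,\nabla U(q/\sqrt{T_x})$, and therefore $|\nabla U_x-\nabla U|\le A/M$. The functions $\sigma_x$ and $\tau_x$ are $O(1/M)$, and so is $m_x^\eps-m_x$ by \eqref{e:moll}. Lemma~\ref{l:compare} thus applies with $\eps$ replaced by $A/M$. By Remark~\ref{r:uniform}, its constant does not depend on $M$. Since $|\CG|\le AMn$, we get
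\begin{equation}\label{e:close}
\frac1n\,\E\sum_v\sup_{t\le t_0}|z_v(t)-\tilde z_v(t)|^2\le\frac AM+o(1)\qquad\text{as }n\to\infty\;.
\end{equation}
Part~1 follows from \eqref{e:close}, exchangeability, Proposition~\ref{p:exact}, and the convergence of the equilibrium processes as $\eps\to0$, which was shown in \S\ref{s:finite}.

For part~2, let $x\in\CS$ and $y\in\CS\cup\CB$. We have $J_{xy}=z\cdot Bz$ for a symmetric matrix $B$ which is the same in both systems. Its norm is at most $A$ and its rank is at most $4nd$, so that $\|B\|_\HS\le A\sqrt n$ uniformly in $M$. By \eqref{e:moments} and \eqref{e:close},
\[
\frac1n\E\bigl|J_{xy}(t)-\tilde J_{xy}(t)\bigr|\le\frac1n\E\,|z-\tilde z|\bigl(|Bz|+|B\tilde z|\bigr)\le\frac A{\sqrt M}+o(1)\;.
\]
By Proposition~\ref{p:exact}, summed over the cells of $y$ if $y$ is a reservoir, $n^{-1}\tilde J_{xy}(t)$ converges to $\kappa^\eps_t\bar P_{xy}(T_x-T_y)$. Finally, $\kappa^\eps_t\to\kappa_t$ as $M\to\infty$ by \eqref{e:moll}.
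\end{proof}

\end{document}
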